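\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,noend,noline]{algorithm2e}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\cube}{\{0,1\}^n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}^-}
\newcommand{\bS}{\boldsymbol{S}}
\newcommand{\bM}{\boldsymbol{M}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bz}{\boldsymbol{z}}
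\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\beps}{\boldsymbol{\eps}}
\newcommand{\bY}{\boldsymbol{Y}}
\newcommand{\avg}{\bar{\eps}}
\newcommand{\Restrict}{\textup{\texttt{Restrict}}}
\newcommand{\close}{\textup{\textsf{close}}}
\newcommand{\far}{\textup{\textsf{far}}}

\title{Testing Monotonicity of Boolean Functions under Ising Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a nonadaptive algorithm that tests monotonicity of a function $f\colon\cube\to\{0,1\}$ with $\widetilde O(\sqrt n/\eps^2)$ queries when distance is measured under an Ising distribution. The distribution may have arbitrary external fields. We require that the total interaction strength at each site be bounded and that the \emph{ferromagnetic} interactions satisfy Dobrushin's condition. In particular, antiferromagnets of bounded degree are covered at every temperature. Under the same hypotheses, we approximate the distance to monotonicity within a factor of $\widetilde O(\sqrt n)$ and prove a directed Talagrand inequality with a dimension-free constant. Such results were previously known for product distributions.

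Ding and Mossel (Electron.\ Commun.\ Probab., 2014) asked under which assumptions the edge test for monotonicity is sound for a ferromagnetic Ising model. We show that Dobrushin's condition suffices and that its constant cannot be improved. For the Curie--Weiss model, which is the example they considered, this gives the exact range of temperatures. Our main tool adapts the random restrictions of Pallavoor, Raskhodnikova, and Waingarten. We write the Ising distribution as a mixture of uniform distributions on subcubes and prove that, on average, the subcubes retain a constant fraction of the distance to monotonicity.
\end{abstract}

\section{Introduction}\label{sec:intro}

A property tester~\cite{RS96,GGR98} reads a small part of a function and decides whether the function has a given property or must be changed on a substantial part of its domain to acquire it. What counts as substantial is determined by a distribution on the domain. In high dimensions, the analysis of a tester usually depends on the coordinates being independent under that distribution.

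This paper is about testing monotonicity when the coordinates are dependent. A function $f\colon\cube\to\R$ is \emph{monotone} if changing an input bit from $0$ to $1$ never lowers its value. For a Boolean function $f$ and a distribution $\pi$ on $\cube$, let $\eps_\pi(f)$ be the minimum of $\Pr_{\bx\sim\pi}[f(\bx)\ne g(\bx)]$ over monotone Boolean functions $g$. We omit the subscript when $\pi$ is uniform. An \emph{$\eps$-tester under $\pi$} queries $f$ and, with probability at least $2/3$, accepts if $f$ is monotone and rejects if $\eps_\pi(f)\ge\eps$. It has \emph{one-sided error} if it never rejects a monotone function. Throughout, $n\ge2$.

We consider the standard model of pairwise dependence. Write $\sigma_i=2x_i-1$. The \emph{Ising distribution} with a symmetric interaction matrix $J$ (with zero diagonal) and external fields $h\in\R^n$ is
\[
\pi(x)=\frac1Z\exp\Big(\sum_{i<j}J_{ij}\sigma_i\sigma_j+\sum_i h_i\sigma_i\Big),
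\]
where $Z$ is the normalizing constant. It is \emph{ferromagnetic} if all $J_{ij}\ge0$ and \emph{antiferromagnetic} if all $J_{ij}\le0$.

\begin{definition}[Edges and their weight]\label{def:edges}
An \emph{$i$-edge} is a pair $e=(e^-,e^+)$ of points of $\cube$ that agree outside coordinate $i$ and have $e^-_i=0$ and $e^+_i=1$. It is \emph{decreasing} for $f$ if $f(e^-)>f(e^+)$. Set
\[
\delta_\pi(f)=\frac1n\sum_{e\text{ decreasing for }f}\pi(e^-).
\]
\end{definition}

The \emph{edge test} draws $\bx\sim\pi$, picks a uniformly random edge at $\bx$, and rejects if this edge is decreasing. It rejects with probability at least $\delta_\pi(f)$. For the uniform distribution, Goldreich et al.~\cite{GGLRS00} proved that $\delta_\pi(f)=\Omega(\eps_\pi(f)/n)$. Stronger inequalities of this type underlie the $\widetilde O(\sqrt n/\eps^2)$-query tester of Khot, Minzer, and Safra~\cite{KMS18} and the $\widetilde O(\sqrt n)$-approximation of the distance to monotonicity by Pallavoor, Raskhodnikova, and Waingarten~\cite{PRW22}.

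Ding and Mossel~\cite[Question~1.2]{DM14} asked under which assumptions a ferromagnetic Ising distribution satisfies
\begin{equation}\label{eq:DM}
\delta_\pi(f)\ge\big(\eps_\pi(f)/n\big)^{a}\qquad\text{for all Boolean }f,
\end{equation}
with a fixed exponent $a$. They showed that \eqref{eq:DM} fails for the Ising model on the complete graph (the Curie--Weiss model) at low temperature. To our knowledge, neither \eqref{eq:DM} nor a polynomial-query tester was known for any range of constant temperatures on the complete graph or on a lattice.

\subsection{Our Contributions}

Our bounds depend on two parameters. The first measures only how much the bits \emph{encourage} one another. Let $x^{(i\to b)}$ be $x$ with its $i$th bit set to $b$, and let $x^{(i)}$ be $x$ with its $i$th bit flipped.

\begin{definition}[The parameters $\kappa$, $B$, and $K$]\label{def:kappa}
Let $\pi$ have full support on $\cube$. Let $p_j(x)$ be the probability under $\pi$ that bit $j$ is $1$, given that the other bits are as in $x$. For $i\neq j$, let
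\[
r_{ij}=\max_x\,\max\big\{0,\ p_j(x^{(i\to1)})-p_j(x^{(i\to0)})\big\}.
\]
Let $\kappa\ge0$ be the largest eigenvalue of the symmetric matrix with zero diagonal and off-diagonal entries $\sqrt{r_{ij}r_{ji}}$. For an Ising distribution with $\kappa<1$, also set
\[
B=\max_i\sum_j|J_{ij}|\qquad\text{and}\qquad K=\frac{20e^{2B}}{1-\kappa}.
\]
\end{definition}

The condition $\kappa<1$ is a spectral form of Dobrushin's condition~\cite{Dob68,Hay06} in which negative influences are ignored. For an Ising distribution, $p_j(x)=\frac12+\frac12\tanh(h_j+\sum_kJ_{jk}\sigma_k)$. Since $\tanh(t+s)-\tanh(t-s)\le2\tanh s$ for $s\ge0$, we get
\begin{equation}\label{eq:kappa-ising}
\kappa\le\max_i\sum_{j:\,J_{ij}>0}\tanh J_{ij},
\end{equation}
whatever the fields are. Thus, every antiferromagnet has $\kappa=0$, and a ferromagnet with coupling $\beta$ on a graph of maximum degree $\Delta$ has $\kappa\le\Delta\tanh\beta$.

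\subsubsection{Testing Monotonicity and Approximating the Distance}

The algorithms below know $J$ and $h$ and draw samples from $\pi$. They are \emph{nonadaptive}: no query depends on the answer to another. When $K$ is constant, they match the bounds of~\cite{KMS18,PRW22} for the uniform distribution.

\begin{theorem}[Algorithms]\label{thm:alg}
Let $\pi$ be an Ising distribution with $\kappa<1$.
\begin{enumerate}
\item There is a nonadaptive $\eps$-tester under $\pi$ with one-sided error that makes $\widetilde O(K^2\sqrt n/\eps^2)$ queries and draws $\widetilde O(K/\eps)$ samples.
\item There is a nonadaptive algorithm that, given $\alpha\in(0,1/2)$ and oracle access to a function $f$ with $\eps_\pi(f)\ge\alpha$, makes $\poly(n,K/\alpha)$ queries and outputs $\hat\eps$ such that, with probability at least $2/3$,
\[
\eps_\pi(f)\le\hat\eps\le O\big(K\sqrt{n\log n}\big)\cdot\eps_\pi(f).
\]
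\end{enumerate}
\end{theorem}

The uniform distribution is an Ising distribution with $K=20$, so known lower bounds show that the exponent of $n$ is optimal in both parts. Nonadaptive testers need $\widetilde\Omega(\sqrt n)$ queries~\cite{CWX17}, and for every constant $c>0$, a nonadaptive $n^{1/2-c}$-approximation needs superpolynomially many queries~\cite{PRW22}.

\subsubsection{Directed Isoperimetric Inequalities}

Our answer to the question of Ding and Mossel needs no bound on $B$ and is not restricted to pairwise interactions.

\begin{theorem}[Edge Inequality]\label{thm:edge}
Let $\pi$ be any distribution with full support on $\cube$ and $\kappa<1$. Then every $f\colon\cube\to\{0,1\}$ satisfies
\[
\delta_\pi(f)\ge\frac{1-\kappa}{4n}\cdot\eps_\pi(f).
\]
\end{theorem}

Since $\eps_\pi(f)/n\le\min\{1/4,1/n\}$, inequality \eqref{eq:DM} holds with $a=b+2$ whenever $1-\kappa\ge n^{-b}$. Repeating the edge test $O(n/((1-\kappa)\eps))$ times gives a tester that uses only samples from $\pi$ and an upper bound on $\kappa$.

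We also extend the robust directed Talagrand inequality of~\cite{KMS18,PRW22}. Given a coloring $\col$ of the decreasing edges of $f$ in red and blue, charge each red edge $e$ to $e^-$ and each blue edge $e$ to $e^+$. Let $I^-_{f,\col}(x)$ be the number of edges charged to $x$.

\begin{theorem}[Directed Talagrand Inequality]\label{thm:tal}
There is a universal constant $c>0$ such that, for every Ising distribution $\pi$ with $\kappa<1$, every $f\colon\cube\to\{0,1\}$, and every coloring $\col$,
\[
\E_{\bx\sim\pi}\Big[\sqrt{I^-_{f,\col}(\bx)}\Big]\ge\frac cK\cdot\eps_\pi(f).
\]
\end{theorem}

\subsubsection{Sharpness of the Threshold}

Given a $d$-regular graph $G$ and $\beta>0$, let $\pi_{G,\beta}$ be the Ising distribution with $h=0$, with $J_{ij}=\beta/d$ on the edges of $G$, and with $J_{ij}=0$ elsewhere. It has $B=\beta$ and $\kappa\le d\tanh(\beta/d)\le\beta$.

\begin{theorem}[Failure above the Threshold]\label{thm:sharp}
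For every $\beta>1$, there are $\theta,c>0$ such that the following holds for all sufficiently large $n$. Let $G$ be a $d$-regular graph on $n$ vertices whose second largest adjacency eigenvalue is at most $\theta d$, and let $\pi=\pi_{G,\beta}$. Then some Boolean function $f$ has $\eps_\pi(f)\ge1/3$ and $\delta_\pi(f)\le e^{-cn}$.
\end{theorem}

This extends the Curie--Weiss example of~\cite{DM14} to expanders, including those of large constant degree~\cite{LPS88}. It shows that no bound $\kappa\le\kappa_0$ with a constant $\kappa_0>1$ implies \eqref{eq:DM}. On the other hand, if $\beta\le1$, then $1-\kappa\ge1-d\tanh(1/d)\ge1/(5d^2)$, so Theorem~\ref{thm:edge} applies. Therefore, for the Curie--Weiss model, and for every family of regular graphs whose second eigenvalue is $o(d)$, \emph{inequality \eqref{eq:DM} holds with a fixed exponent if and only if $\beta\le1$}.

Two questions remain open. For a particular sparse graph, such as the square lattice, we do not know whether \eqref{eq:DM} holds at all temperatures between Dobrushin's threshold and the critical one. Also, Theorem~\ref{thm:sharp} rules out the edge test, but not every efficient tester.

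\subsubsection{Connection Between Ising Distributions and Random Restrictions}

The idea we take from Pallavoor et al.~\cite[Section~3]{PRW22} is to analyze $f$ through its restrictions to \emph{random} subcubes. The decreasing edges of a restriction are decreasing edges of $f$, so an inequality for $f$ follows once its distance to monotonicity is accounted for by the restrictions. They let each coordinate be free with probability $p$, and use the randomness of the free set to remove a logarithmic factor from the inequality of~\cite{KMS18}.

We use such restrictions to change the distribution. We sample $\bx\sim\pi$ and freeze a random set of its coordinates, in a way that depends on $\bx$, so that the conditional distribution of the free coordinates is exactly uniform. The difficulty is to show that the restrictions retain the distance to monotonicity. This is not automatic: it fails for the distributions in Theorem~\ref{thm:sharp}. Our Key Lemma (Lemma~\ref{lem:key}) shows that they retain a $1/K$ fraction of it. Its proof also depends on the randomness of the free set. Averaging the repairs of the restrictions over the free set produces a real-valued function that is close to $f$ and almost monotone along edges. We then repair this function using a new directed Poincar\'e inequality for $\pi$ (Theorem~\ref{thm:poincare}).

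\subsection{Comparison to Other Possible Approaches}

A direct comparison with the uniform distribution does not help, since the ratio $2^n\pi(x)$ can be exponentially large on typical points. The classical proofs~\cite{GGLRS00,DGLRRS99} repair one direction at a time by exchanging the values on decreasing edges. An exchange can move a decreasing edge in another direction to a parallel position. Under $\pi$, the two positions have different weights, and these changes can accumulate over the $n$ directions.

A ferromagnet can also be written as the image of a product distribution under a monotone map $T$, and one could test $f\circ T$. However, a repair of $f\circ T$ does not readily give a repair of $f$, because averaging a monotone function over the fibers of $T$ can destroy monotonicity. For example, take uniform $u_1\in\{0,1\}$ and $u_2\in\{0,1,2\}$, and let $x_1=u_1$ and $x_2=\one[u_1+u_2\ge2]$. The conditional mean of $\one[u_2=2]$ is $1$ at $x=(0,1)$ and $1/2$ at $x=(1,1)$.

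\subsection{Previous Work}

For Boolean functions under the uniform distribution, the testers of~\cite{GGLRS00,DGLRRS99} were improved in~\cite{CS16,KMS18}, and nearly matching lower bounds appear in~\cite{CWX17} (nonadaptive) and~\cite{CCCPS25} (adaptive). Product distributions are treated in~\cite{CDJS17,BCS20,BKKM23,BCS23}. Like our Key Lemma, the domain reduction of~\cite{BCS20} preserves the distance to monotonicity under a random restriction, but it relies on independence of the coordinates. If the distribution is arbitrary and unknown, exponentially many queries are necessary~\cite{HK07}.

The closest work to Theorem~\ref{thm:poincare} is that of Fei and Ferreira Pinto~\cite{FF25}, who proved it for the uniform distribution, building on~\cite{FP24}. We follow their method of running a directed heat flow. What is new is the estimate that makes the flow converge under a non-product distribution. It is a one-sided relative of the Bochner-type estimates for Glauber dynamics in~\cite{BCDP06}. Chen, Chen, and Zhang~\cite{CCZ26} derive undirected Talagrand-type inequalities from curvature conditions. The first question of Ding and Mossel~\cite[Question~1.1]{DM14}, on the mixing time of the random walk in a monotone subset of the hypercube, was recently answered by Chen and Peres~\cite{CP26}.

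\section{A Monotonicity Tester for Ising Distributions}\label{sec:tester}

In this section, we state the Key Lemma, derive Theorem~\ref{thm:tal} and part~1 of Theorem~\ref{thm:alg} from it, and then prove it. Random variables are set in boldface. For $S\subseteq[n]$ and $z\in\{0,1\}^{\overline S}$, we write $f(\cdot,z)$ for the function on $\{0,1\}^S$ obtained by fixing the coordinates outside $S$ to $z$.

For each set $T\subseteq[n]$ of size one or two, define a weight $w_T(x)\ge1$ by
\[
w_{\{i\}}(x)=e^{h_i\sigma_i+|h_i|},\qquad w_{\{i,j\}}(x)=e^{J_{ij}\sigma_i\sigma_j+|J_{ij}|}.
\]
The weight $w_T(x)$ depends only on $x_T$, and $\pi(x)$ is proportional to $\prod_Tw_T(x)$. Algorithm~\ref{alg:restrict} expands this product as in the representation of Edwards and Sokal~\cite{ES88}.

\begin{algorithm}[ht]
\caption{$\Restrict(J,h)$}\label{alg:restrict}
\DontPrintSemicolon
\nl Sample $\bx\sim\pi$.\;
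\nl Put each $T\subseteq[n]$ of size one or two in $\bM$ independently with probability $1-1/w_T(\bx)$.\;
\nl Let $\bS$ be the set of coordinates that belong to no member of $\bM$, and let $\bz=\bx_{\overline{\bS}}$.\;
\nl \Return{$(\bS,\bz)$}.\;
\end{algorithm}

\begin{fact}\label{fact:uniform}
Conditioned on $(\bS,\bz)$, the string $\bx_{\bS}$ is uniformly distributed on $\{0,1\}^{\bS}$.
\end{fact}

\begin{proof}
The probability that $(\bx,\bM)=(x,M)$ is proportional to
\[
\prod_Tw_T(x)\prod_{T\in M}\Big(1-\frac1{w_T(x)}\Big)\prod_{T\notin M}\frac1{w_T(x)}=\prod_{T\in M}\big(w_T(x)-1\big).
\]
For a fixed $M$, this does not depend on the coordinates outside the members of $M$. So $\bx_{\bS}$ is uniform given $(\bM,\bz)$, and hence also given $(\bS,\bz)$.
\end{proof}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $\pi$ be an Ising distribution with $\kappa<1$, and let $f\colon\cube\to\{0,1\}$. Let $\avg=\E[\eps(f(\cdot,\bz))]$, where $(\bS,\bz)$ is the output of $\Restrict$. Then
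\[
\avg\le\eps_\pi(f)\le K\cdot\avg.
\]
\end{lemma}

We prove Lemma~\ref{lem:key} in Section~\ref{sec:key}. It lets us apply the following two results for the uniform distribution.

\begin{theorem}[{\cite[Theorem~2.9]{PRW22}, improving~\cite{KMS18}}]\label{thm:prw}
There is a universal constant $c>0$ such that, for every Boolean function $F$ on a hypercube of any dimension and every coloring $\col$ of its decreasing edges, the average of $\sqrt{I^-_{F,\col}}$ over the hypercube is at least $c\cdot\eps(F)$.
\end{theorem}

\begin{theorem}[\cite{KMS18}]\label{thm:kms}
For every $\eta\in(0,1)$, there is a nonadaptive $\eta$-tester under the uniform distribution on $\cube$ that has one-sided error and makes $O(\sqrt n\,\eta^{-2})\cdot\poly(\log(n/\eta))$ queries.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:tal}]
Every decreasing edge of $f(\cdot,\bz)$ is a decreasing edge of $f$, and we give it the same color. Then $I^-_{f,\col}(\bx)\ge I^-_{f(\cdot,\bz),\col}(\bx_{\bS})$. Condition on $(\bS,\bz)$ and apply Fact~\ref{fact:uniform} and Theorem~\ref{thm:prw}. Averaging over $(\bS,\bz)$ gives $\E\big[\sqrt{I^-_{f,\col}(\bx)}\big]\ge c\,\avg$, and $\avg\ge\eps_\pi(f)/K$ by Lemma~\ref{lem:key}.
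\end{proof}

Adding dummy variables does not change $\eps(F)$: a monotone approximation of $F$ extends to the larger cube, and one on the larger cube can be restricted to the best setting of the dummy variables. In our algorithms, we therefore regard each $f(\cdot,z)$ as a function of $n$ variables. The tester, Algorithm~\ref{alg:test}, divides its queries among the possible scales of $\eps(f(\cdot,\bz))$ by Levin's standard strategy (see~\cite{Gol17}).

\begin{algorithm}[ht]
\caption{$\texttt{IsingMono}(\eps,J,h,f)$}\label{alg:test}
\DontPrintSemicolon
\SetKwFor{RepeatTimes}{repeat}{times}{end}
\nl Set $\eta\gets\eps/K$ and $L\gets\lceil\log_2(2/\eta)\rceil$.\;
\nl \For{$k=1,\dots,L$}{
\nl \RepeatTimes{$N_k=\lceil12L/(2^k\eta)\rceil$}{
\nl $(\bS,\bz)\gets\Restrict(J,h)$.\;
\nl Run the tester of Theorem~\ref{thm:kms} on $f(\cdot,\bz)$ with parameter $2^{-k}$.\;
}}
\nl Reject if some run rejected, and accept otherwise.\;
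\end{algorithm}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm:alg}]
Algorithm~\ref{alg:test} is nonadaptive. Restrictions of a monotone function are monotone, so it has one-sided error.

Suppose that $\eps_\pi(f)\ge\eps$, and let $\beps=\eps(f(\cdot,\bz))$. By Lemma~\ref{lem:key}, $\E[\beps]\ge\eta$. Since
\[
\beps\le2^{-L}+\sum_{k=1}^L2^{1-k}\,\one[\beps\ge2^{-k}]
\]
and $2^{-L}\le\eta/2$, some $k\in[L]$ satisfies $\Pr[\beps\ge2^{-k}]\ge2^k\eta/(4L)$. For this $k$, each of the $N_k$ independent runs rejects with probability at least $2^k\eta/(6L)$. All of them accept with probability at most $e^{-2}<1/3$.

Finally, $2^L<4/\eta$, so $N_k=O(L/(2^k\eta))$. The number of samples is $\sum_kN_k=O(L/\eta)$, and the number of queries is $\sum_kN_k\cdot\widetilde O(4^k\sqrt n)=\widetilde O(\sqrt n/\eta^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}\label{sec:key}

The inequality $\avg\le\eps_\pi(f)$ is immediate. If $g$ is monotone, then so is $g(\cdot,\bz)$, and by Fact~\ref{fact:uniform}, the expected uniform distance between $f(\cdot,\bz)$ and $g(\cdot,\bz)$ equals $\Pr[f(\bx)\ne g(\bx)]$.

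Here is the plan for the other inequality. We repair every restriction optimally. Different restrictions may assign different values to a point $x$, and we let $\phi(x)$ be the average of these values. If we averaged only over the restrictions in which $i$ is free, we would get a function with no decreasing $i$-edge. So $\phi$ can decrease along an $i$-edge only to the extent that the repaired value is correlated with the event $i\in\bS$. These $n$ events are almost independent, so one random variable cannot be strongly correlated with many of them. Consequently, the total squared decrease of $\phi$ is $O(e^{2B}\avg)$, with no factor of $n$.

To turn this into a bound on the distance, we need an inequality for real-valued functions. Let $\|\phi\|^2=\E_{\bx\sim\pi}[\phi(\bx)^2]$, and define the \emph{conductance} of an edge and the \emph{directed energy} of a function by
\[
c(e)=\frac{\pi(e^-)\pi(e^+)}{\pi(e^-)+\pi(e^+)},\qquad
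\En(\phi)=\sum_ec(e)\max\{0,\phi(e^-)-\phi(e^+)\}^2.
\]
The next theorem is proved in Section~\ref{sec:poincare}.

\begin{theorem}[Directed Poincar\'e Inequality]\label{thm:poincare}
Let $\pi$ have full support and $\kappa<1$. For every $\phi\colon\cube\to\R$, there is a monotone $\psi\colon\cube\to\R$ with
\[
\|\phi-\psi\|^2\le\frac{\En(\phi)}{1-\kappa}.
\]
\end{theorem}

\begin{observation}\label{obs:round}
If $f$ is Boolean and $\psi\colon\cube\to\R$ is monotone, then $\eps_\pi(f)\le4\|f-\psi\|^2$.
\end{observation}

\begin{proof}
The function $\one[\psi\ge1/2]$ is monotone, and $|f-\psi|\ge1/2$ wherever it differs from $f$.
\end{proof}

For each $S\subseteq[n]$, choose $g_S\colon\cube\to\{0,1\}$ so that, for every $z\in\{0,1\}^{\overline S}$, the restriction $g_S(\cdot,z)$ is a monotone function closest to $f(\cdot,z)$ under the uniform distribution. A subscript $x$ on $\Pr$, $\E$, $\Var$, or $\Cov$ will denote conditioning on $\bx=x$ in Algorithm~\ref{alg:restrict}. Define
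\[
\phi(x)=\mathbb{E}_x[g_{\bS}(x)]\qquad\text{and}\qquad v(x)=\Var_x[g_{\bS}(x)].
\]
By Fact~\ref{fact:uniform},
\begin{equation}\label{eq:bias-var}
\avg=\E\big[(f(\bx)-g_{\bS}(\bx))^2\big]=\|f-\phi\|^2+\E[v(\bx)].
\end{equation}

Let $W_i(x)=\prod_{T\ni i}w_T(x)$, so that $\Pr_x[i\in\bS]=1/W_i(x)$. Given $\bx=x$, the random variable $\bxi_i=W_i(x)\one[i\in\bS]-1$ has mean zero. Set
\[
D_i(x)=\Cov_x\big[g_{\bS}(x),\bxi_i\big]\qquad\text{and}\qquad q_i(x)=\frac{\pi(x^{(i)})}{\pi(x)+\pi(x^{(i)})}.
\]

\begin{claim}\label{clm:energy}
$\displaystyle\En(\phi)\le2\,\E\Big[\sum_iq_i(\bx)D_i(\bx)^2\Big]$.
\end{claim}

\begin{proof}
By the definition of $\bxi_i$,
\begin{equation}\label{eq:conditioned}
\phi(x)+D_i(x)=\mathbb{E}_x\big[g_{\bS}(x)\mid i\in\bS\big].
\end{equation}
Fix an $i$-edge $e$. The event $i\in\bS$ says that no set containing $i$ is in $\bM$. Conditioned on it, the other sets are placed in $\bM$ independently, with probabilities that do not depend on $x_i$. Hence, the conditional distribution of $\bS$ is the same for $x=e^-$ and for $x=e^+$. Also, $g_S(e^-)\le g_S(e^+)$ for every $S$ that contains $i$. So the right-hand side of \eqref{eq:conditioned} is no larger at $e^-$ than at $e^+$. That is, $\phi(e^-)-\phi(e^+)\le D_i(e^+)-D_i(e^-)$, and therefore
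\[
\max\{0,\phi(e^-)-\phi(e^+)\}^2\le2D_i(e^-)^2+2D_i(e^+)^2.
\]
Now multiply by $c(e)$, which equals $\pi(x)q_i(x)$ for either endpoint $x$ of $e$, and sum over all edges.
\end{proof}

\begin{claim}\label{clm:bessel}
For every $x\in\cube$, we have $\sum_iq_i(x)D_i(x)^2\le2e^{2B}v(x)$.
\end{claim}

\begin{proof}
Fix $x$ and omit it from $q_i$, $D_i$, $W_i$, and $w_T$. Let $\Gamma$ be the covariance matrix of the random variables $\sqrt{q_i}\,\bxi_i$. We first bound its largest eigenvalue.

For $i\ne j$, the only set that contains both $i$ and $j$ is $\{i,j\}$. So $\Pr_x[i,j\in\bS]=w_{\{i,j\}}/(W_iW_j)$, and $\mathbb{E}_x[\bxi_i\bxi_j]=w_{\{i,j\}}-1\ge0$. As $q_i,q_j\le1$,
\[
\sum_{j\ne i}|\Gamma_{ij}|\le\sum_{j\ne i}\big(w_{\{i,j\}}-1\big)\le\prod_{j\ne i}w_{\{i,j\}}\le e^{2B}.
\]
For the diagonal, $\mathbb{E}_x[\bxi_i^2]=W_i-1$ and $\pi(x^{(i)})/\pi(x)=W_i(x^{(i)})/W_i(x)$. Hence,
\[
\Gamma_{ii}\le q_iW_i=\frac{W_i(x)W_i(x^{(i)})}{W_i(x)+W_i(x^{(i)})}\le\min\big\{W_i(x),W_i(x^{(i)})\big\}\le e^{2B}.
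\]
The last inequality holds because $w_{\{i\}}$ equals $1$ at one of the points $x$ and $x^{(i)}$. (This is why the fields do not appear in the bound.) Every row of $\Gamma$ thus has absolute sum at most $2e^{2B}$, and so every eigenvalue is at most $2e^{2B}$.

Let $u_i=\sqrt{q_i}\,D_i$. By the Cauchy--Schwarz inequality,
\[
|u|^2=\Cov_x\Big[g_{\bS}(x),\ \sum_iu_i\sqrt{q_i}\,\bxi_i\Big]\le\sqrt{v(x)\cdot u^{\mathsf T}\Gamma u}\le\sqrt{2e^{2B}v(x)}\cdot|u|,
\]
which proves the claim.
\end{proof}

Let $C=4e^{2B}/(1-\kappa)$. The two claims give $\En(\phi)\le4e^{2B}\,\E[v(\bx)]$. By Theorem~\ref{thm:poincare}, some monotone $\psi$ has $\|\phi-\psi\|^2\le C\,\E[v(\bx)]$. Using the triangle inequality, the Cauchy--Schwarz inequality, and \eqref{eq:bias-var}, we obtain
\[
\|f-\psi\|^2\le\Big(\|f-\phi\|+\sqrt{C\,\E[v(\bx)]}\Big)^2\le(1+C)\,\avg\le\frac{5e^{2B}}{1-\kappa}\,\avg.
\]
Observation~\ref{obs:round} now gives $\eps_\pi(f)\le K\avg$. This proves Lemma~\ref{lem:key}.

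\section{A Directed Poincar\'e Inequality for Dependent Coordinates}\label{sec:poincare}

Here we prove Theorems~\ref{thm:poincare} and~\ref{thm:edge}. The distribution $\pi$ is any distribution with full support.

For a function $\phi$ on points, let $\nabla\phi(e)=\phi(e^+)-\phi(e^-)$. For functions on edges, we use the inner product $\langle U,V\rangle_c=\sum_ec(e)U(e)V(e)$ and its norm $\|\cdot\|_c$. The adjoint of $\nabla$, with respect to this inner product and that of $L^2(\pi)$, is
\[
\nabla^*V(x)=\frac1{\pi(x)}\Big(\sum_{e:\,e^+=x}c(e)V(e)-\sum_{e:\,e^-=x}c(e)V(e)\Big).
\]
Let $V_\phi=\max\{0,-\nabla\phi\}$, so that $\En(\phi)=\|V_\phi\|_c^2$. Moving $\phi$ in the direction $\nabla^*V_\phi$ raises its value at the upper endpoint of each decreasing edge and lowers it at the lower endpoint. The following lemma says that these contributions cannot cancel.

\begin{lemma}\label{lem:bochner}
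Every $\phi\colon\cube\to\R$ satisfies $\|\nabla^*V_\phi\|^2\ge(1-\kappa)\|V_\phi\|_c^2$.
\end{lemma}

\begin{proof}
Write $V=V_\phi$, and abbreviate $V(e)$ and $c(e)$ as $V_e$ and $c_e$. Expand the square in $\|\nabla^*V\|^2$. The terms that involve a single edge contribute
\[
\sum_ec_e^2V_e^2\Big(\frac1{\pi(e^-)}+\frac1{\pi(e^+)}\Big)=\|V\|_c^2.
\]
Each remaining term involves two distinct edges with a common endpoint. Such edges lie in a unique two-dimensional face of the hypercube, which we call a \emph{square}.

Consider a square in directions $i<j$. Name its corners $00,10,01,11$ by the values of $(x_i,x_j)$, and denote their probabilities by $\pi_{00},\pi_{10},\pi_{01},\pi_{11}$. Its $i$-edges are $a=(00,10)$ and $a'=(01,11)$. Its $j$-edges are $b=(00,01)$ and $b'=(10,11)$. The square contributes $2Q$ to $\|\nabla^*V\|^2$, where
\[
Q=m_{00}V_aV_b+m_{11}V_{a'}V_{b'}-m_{10}V_aV_{b'}-m_{01}V_{a'}V_b
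\]
and
\[
m_{00}=\frac{c_ac_b}{\pi_{00}},\qquad m_{11}=\frac{c_{a'}c_{b'}}{\pi_{11}},\qquad m_{10}=\frac{c_ac_{b'}}{\pi_{10}},\qquad m_{01}=\frac{c_{a'}c_b}{\pi_{01}}.
\]

\begin{claim}\label{clm:square}
For every $s>0$,
\[
2Q\ge-s\,r_{ij}\big(c_aV_a^2+c_{a'}V_{a'}^2\big)-s^{-1}r_{ji}\big(c_bV_b^2+c_{b'}V_{b'}^2\big).
\]
\end{claim}

\begin{proof}
We have $\nabla\phi(a)-\nabla\phi(a')=\nabla\phi(b)-\nabla\phi(b')$, and the map $t\mapsto\max\{0,-t\}$ is nonincreasing. So $V_a-V_{a'}$ and $V_b-V_{b'}$ cannot have opposite signs. That is,
\begin{equation}\label{eq:P}
P:=V_aV_b+V_{a'}V_{b'}-V_aV_{b'}-V_{a'}V_b=(V_a-V_{a'})(V_b-V_{b'})\ge0.
\end{equation}
For an edge $e$, let $p_e=\pi(e^+)/(\pi(e^-)+\pi(e^+))$. Then $c_e/\pi(e^-)=p_e$ and $c_e/\pi(e^+)=1-p_e$. Substituting into the definitions of the four coefficients gives
\begin{equation}\label{eq:m}
\begin{aligned}
m_{10}-m_{00}&=c_a\,(p_{b'}-p_b), &\qquad m_{01}-m_{11}&=c_{a'}(p_{b'}-p_b),\\
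m_{01}-m_{00}&=c_b\,(p_{a'}-p_a), & m_{10}-m_{11}&=c_{b'}(p_{a'}-p_a).
\end{aligned}
\end{equation}
Both $p_{b'}-p_b$ and $p_{a'}-p_a$ have the sign of $\pi_{00}\pi_{11}-\pi_{10}\pi_{01}$. By Definition~\ref{def:kappa}, $p_{b'}-p_b\le r_{ij}$ and $p_{a'}-p_a\le r_{ji}$.

Suppose first that $\pi_{00}\pi_{11}\le\pi_{10}\pi_{01}$. By \eqref{eq:m}, there is an $m>0$ with $\max\{m_{10},m_{01}\}\le m\le\min\{m_{00},m_{11}\}$. Since $V\ge0$, we get $Q\ge mP\ge0$, and the claim holds.

Suppose next that $\pi_{00}\pi_{11}>\pi_{10}\pi_{01}$. Now there is an $m>0$ with $\max\{m_{00},m_{11}\}\le m\le\min\{m_{10},m_{01}\}$. By \eqref{eq:P},
\[
-Q\le mP-Q=(m-m_{00})V_aV_b+(m-m_{11})V_{a'}V_{b'}+(m_{10}-m)V_aV_{b'}+(m_{01}-m)V_{a'}V_b.
\]
All four coefficients are nonnegative. Apply $2V_eV_{e'}\le sV_e^2+s^{-1}V_{e'}^2$ to each product, with $e\in\{a,a'\}$ and $e'\in\{b,b'\}$. The number $m$ cancels, and we are left with
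\[
-2Q\le s(m_{10}-m_{00})V_a^2+s(m_{01}-m_{11})V_{a'}^2+s^{-1}(m_{01}-m_{00})V_b^2+s^{-1}(m_{10}-m_{11})V_{b'}^2.
\]
The claim follows from \eqref{eq:m}.
\end{proof}

Let $N_i\ge0$ be defined by $N_i^2=\sum_{i\text{-edges }e}c_eV_e^2$. Each $i$-edge and each $j$-edge lies in exactly one square in directions $i,j$. By Claim~\ref{clm:square}, these squares together contribute at least $-s\,r_{ij}N_i^2-s^{-1}r_{ji}N_j^2$, for every $s>0$. The supremum of this bound over $s$ is $-2\sqrt{r_{ij}r_{ji}}\,N_iN_j$. Therefore,
\[
\|\nabla^*V\|^2\ge\sum_iN_i^2-\sum_{i\ne j}\sqrt{r_{ij}r_{ji}}\,N_iN_j\ge(1-\kappa)\sum_iN_i^2=(1-\kappa)\|V\|_c^2.\qedhere
\]
\end{proof}

The rest of the argument is the directed heat flow of~\cite{FP24,FF25}.

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
The map $\phi\mapsto\nabla^*V_\phi$ is Lipschitz on a finite-dimensional space. So the equation
\[
\dot\phi_t=\nabla^*V_{\phi_t},\qquad\phi_0=\phi,
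\]
has a unique continuously differentiable solution for all $t\ge0$. Write $V_t=V_{\phi_t}$. The function $y\mapsto\max\{0,-y\}^2$ is continuously differentiable, and
\[
\frac{d}{dt}\|V_t\|_c^2=-2\langle V_t,\nabla\dot\phi_t\rangle_c=-2\|\nabla^*V_t\|^2.
\]
If $V_t$ vanishes at some time, the solution is constant from then on. Before that, Lemma~\ref{lem:bochner} gives
\[
\frac d{dt}\|V_t\|_c=-\frac{\|\nabla^*V_t\|^2}{\|V_t\|_c}\le-\sqrt{1-\kappa}\,\|\dot\phi_t\|\le-(1-\kappa)\|V_t\|_c.
\]
Integrating the first inequality, we get $\int_0^\infty\|\dot\phi_t\|\,dt\le\|V_0\|_c/\sqrt{1-\kappa}$. Hence, $\phi_t$ converges to a function $\psi$ with $\|\phi-\psi\|^2\le\En(\phi)/(1-\kappa)$. The second inequality shows that $V_t\to0$. So $\psi$ has no decreasing edge, which means that it is monotone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
For Boolean $f$, the energy $\En(f)$ is the total conductance of the decreasing edges. Since $c(e)\le\pi(e^-)$, it is at most $n\,\delta_\pi(f)$. By Theorem~\ref{thm:poincare} and Observation~\ref{obs:round}, $\eps_\pi(f)\le4n\,\delta_\pi(f)/(1-\kappa)$.
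\end{proof}

\section{Failure of the Edge Test above the Threshold}\label{sec:sharp}

As in the example of~\cite{DM14}, the function we use is the antimajority. All its decreasing edges lie in the middle layers of the hypercube, and for $\beta>1$ these layers have exponentially small probability.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For $t\in[0,1)$, let
\[
H(t)=\frac{1+t}2\ln(1+t)+\frac{1-t}2\ln(1-t)=\frac{t^2}2+O(t^4).
\]
Since $\beta>1$, we can fix $t$ for which $\gamma=\beta t^2/2-H(t)$ is positive. Set $\theta=\gamma/\beta$ and $c=\gamma/4$.

Let $A$ be the adjacency matrix of $G$, so that $\pi(x)=Z^{-1}\exp(\frac\beta{2d}\sigma^{\mathsf T}A\sigma)$. Let $\mu$ be the product distribution under which each $\sigma_i$ has mean $t$. Its entropy is $n(\ln2-H(t))$, and the mean of $\sigma^{\mathsf T}A\sigma$ under it is $t^2dn$. By Jensen's inequality,
\[
\ln Z\ge\sum_x\mu(x)\Big(\frac\beta{2d}\sigma^{\mathsf T}A\sigma-\ln\mu(x)\Big)=n(\ln2+\gamma).
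\]
Let $X$ be the set of points with $|\sum_i\sigma_i|\le2$. Splitting $\sigma$ into its components parallel and orthogonal to the all-ones vector shows that $\sigma^{\mathsf T}A\sigma\le4d/n+\theta dn$ on $X$. Thus, for sufficiently large $n$,
\[
\pi(X)\le\frac{2^n}Z\,e^{2\beta/n+\gamma n/2}\le e^{2\beta/n-\gamma n/2}\le e^{-cn}.
\]

Let $f(x)=\one[\sum_i\sigma_i<0]$. The lower endpoint of every decreasing edge is in $X$, and each point is the lower endpoint of at most $n$ edges. So $\delta_\pi(f)\le\pi(X)\le e^{-cn}$.

It remains to bound the distance. The distribution $\pi$ is invariant under $\sigma\mapsto-\sigma$, so $s=\E[f(\bx)]$ lies between $(1-\pi(X))/2\ge1/3$ and $1/2$. Let $g$ be a monotone Boolean function, and let $u=\E[g(\bx)]$. By the FKG inequality~\cite{FKG71}, any two monotone functions are nonnegatively correlated under a ferromagnetic Ising distribution. Applied to $1-f$ and $g$, this gives $\E[f(\bx)g(\bx)]\le su$. Therefore,
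\[
\Pr[f(\bx)\ne g(\bx)]\ge s+u-2su\ge s\ge1/3.\qedhere
\]
\end{proof}

For these distributions, the proof of Theorem~\ref{thm:tal}, applied with all edges colored red, shows that $\avg=O(n\,\delta_\pi(f))$. So the restrictions retain only an exponentially small part of the distance, and the hypothesis $\kappa<1$ cannot be dropped from Lemma~\ref{lem:key}.

\section{From Restrictions to Distance Approximation}\label{sec:approx}

To approximate $\eps_\pi(f)$, it suffices by Lemma~\ref{lem:key} to approximate $\avg$. We do this by running the following tolerant tester on a sample of restrictions.

\begin{lemma}[{\cite[Lemma~2.1]{PRW22}}]\label{lem:prw-tolerant}
There are a number $\Lambda=O(\sqrt{n\log n})$ with $\Lambda\ge1$ and a nonadaptive algorithm with the following guarantee. Given $\tau\in(0,1/2)$ and oracle access to $F\colon\cube\to\{0,1\}$, it makes $\poly(n,1/\tau)$ queries. With probability at least $2/3$, it answers $\close$ if $\eps(F)\le\tau/\Lambda$ and answers $\far$ if $\eps(F)\ge\tau$.
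\end{lemma}

\begin{proof}[Proof of part 2 of Theorem~\ref{thm:alg}]
Set $\eta=\alpha/K$, $L=\lceil\log_2(4/\eta)\rceil$, and $N=\lceil40/\eta\rceil$. By Lemma~\ref{lem:key}, $\avg\ge\eta$. Call $\Restrict$ independently $N$ times, and let $\beps_1,\dots,\beps_N$ be the distances to monotonicity of the resulting restrictions of $f$.

For each $t\in[N]$ and each $k\in\{2,\dots,L\}$, run the algorithm of Lemma~\ref{lem:prw-tolerant} on the $t$th restriction with $\tau=2^{-k}$. Use the majority of $O(\log(NL))$ repetitions to reduce its error probability to $1/(10NL)$. Let $\bY_t=2^{1-k}$ for the smallest $k$ with answer $\far$, and let $\bY_t=2^{-L}$ if there is no such $k$. Output
\[
\hat\eps=\frac{2K}N\sum_{t=1}^N\bY_t.
\]
The algorithm is nonadaptive and makes $\poly(n,K/\alpha)$ queries.

With probability at least $9/10$, every answer $\close$ for a pair $(t,k)$ implies $\beps_t<2^{-k}$, and every answer $\far$ implies $\beps_t>2^{-k}/\Lambda$. Since $\beps_t\le1/2$ always holds, it follows that
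\[
\beps_t\le\bY_t\le2\Lambda\beps_t+\eta/4\qquad\text{for all }t\in[N].
\]
Each $\beps_t$ has mean $\avg$ and variance at most $\avg$. By Chebyshev's inequality, their average lies in $[\avg/2,\,3\avg/2]$ with probability at least $1-4/(N\avg)\ge9/10$. When both events occur,
\[
K\avg\le\hat\eps\le2K\big(3\Lambda\avg+\eta/4\big)\le8K\Lambda\avg.
\]
By Lemma~\ref{lem:key}, $\eps_\pi(f)\le\hat\eps\le8K\Lambda\cdot\eps_\pi(f)$ with probability at least $4/5$.
\end{proof}

\end{document}
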